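\documentclass{amsart}
\usepackage[margin=95pt]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bt}{\boldsymbol{\theta}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

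\title[A subexponential $abc$ inequality with a perfect power]
{A subexponential $abc$ inequality with a perfect power,\\ Szpiro's conjecture and the Ramanujan tau function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n\ge 2$ and let $a+b=c$, where $a$, $b$, $c$ are coprime non-zero integers. Let $R$ be the product of the primes that divide $ab$ and of the primes whose exponent in $c$ is not a multiple of $n$. We prove the effective bound
\[
\log\max\{|a|,|b|\}\;\ll_{n,\varepsilon}\;R^{\varepsilon}.
\]
Thus the subexponential form of the $abc$ conjecture remains true when an arbitrary $n$-th power is deleted from one of the terms. We deduce the subexponential Szpiro inequality $\log|\Delta_E|\ll_\varepsilon N_E^{\varepsilon}$ for every elliptic curve over $\Q$ with non-trivial rational torsion or a rational $3$-isogeny. We also show that the radical of a non-zero value $\tau(p^3)$ grows faster than any power of $\log p$. The proof uses no linear forms in logarithms. It rests on Dirichlet's approximation theorem, a semistable parabolic bundle on the projective line, and an interpolation determinant that is highly divisible by small primes.
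\end{abstract}
\maketitle

\section{Introduction}

Write $\tau(k)$ for the coefficient of $q^k$ in Ramanujan's cusp form $q\prod_{j\ge1}(1-q^j)^{24}$. Its values at the powers of a prime $p$ are polynomials in $\tau(p)$ and $p^{11}$; for instance
\begin{equation}\label{eqn:tau23}
\tau(p^2)=\tau(p)^2-p^{11},\qquad \tau(p^3)=\tau(p)\bigl(\tau(p)^2-2p^{11}\bigr).
\end{equation}
A restriction on the prime factors of such a value therefore leads to a ternary equation that involves an unknown perfect power. Let $P(k)$ be the greatest prime factor of $k$, and $\Rad(k)$ the product of its prime factors. Bennett, Gherga, Patel and Siksek \cite{BGPS} applied a theorem of Bugeaud \cite{Bug} to these equations, and showed that
\begin{equation}\label{eqn:BGPS}
P(\tau(p^k))\;\gg_k\;\log\log p\qquad\text{whenever $k\ge2$ and $\tau(p)\ne0$.}
\end{equation}
The double logarithm reflects a general feature of the subject: effective bounds for the solutions of ternary equations have been exponential in the product of the primes involved. The model is the theorem of Stewart and Yu \cite{SY}, that coprime positive integers with $a+b=c$ satisfy $\log c\ll_\varepsilon\Rad(abc)^{1/3+\varepsilon}$.

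For this last equation the exponential barrier has recently given way. Pasten \cite{PaInv} obtained subexponential bounds under side conditions. Zhang has proposed a proof that $\log c\ll_\varepsilon \Rad(abc)^{\varepsilon}$ in general (see the account in \cite{PaABC}), and Pasten \cite{PaABC} has shown that
\begin{equation}\label{eqn:Pasten}
\log\log c\;\ll\;\frac{\log\Rad(abc)}{\log\log\Rad(abc)}.
\end{equation}
These results say very little when $c$ is a perfect power, say a square, since $\Rad(c)$ may then be as large as $\sqrt c$. The problem of bounding a perfect power in terms of the primes that divide its two summands is classical \cite[Chapter 9]{ShTi}. It can be treated by factoring over a number field that depends on $a$ and $b$, or through modularity \cite{BeBi,vKM}. The first route brings in a regulator, and the second the dimension of a space of newforms. To our knowledge, every bound obtained so far for the logarithm of the power is at least a fixed power of $\Rad(ab)$.

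In this paper we remove this second barrier. We write $\log_1x=\max\{1,\log x\}$ and $\log_{k+1}x=\log_1(\log_kx)$. For $n\ge2$ and a non-zero integer $c$, put
\[
\Rad_n(c)=\prod_{n\,\nmid\,\ord_p(c)}p .
\]
Thus $\Rad_n(c)=1$ when $c$ is an $n$-th power, and $\Rad_2(c)$ is the squarefree part of $|c|$.

\begin{thm}\label{thm:main}
Let $n\ge2$. There is an effectively computable constant $\kappa$, depending only on $n$, with the following property. Let $a$, $b$, $c$ be coprime non-zero integers with $a+b=c$, and put
\[
H=\max\{|a|,|b|\},\qquad R=\Rad(ab)\cdot\Rad_n(c).
\]
Then
\[
\log H\;\le\;\exp\Bigl(\kappa\cdot\frac{\log_3R}{\log_2R}\cdot\log R\Bigr).
\]
In particular $\log H\ll_{n,\varepsilon}R^\varepsilon$ for every $\varepsilon>0$.
\end{thm}

For comparison, the $abc$ conjecture predicts $H\ll_\varepsilon R^{n/(n-1)+\varepsilon}$. Theorem~\ref{thm:main} follows from a more precise inequality.

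\begin{thm}\label{thm:precise}
With the notation of Theorem~\ref{thm:main}, there is an effectively computable $\kappa'$, depending only on $n$, such that for every real $B\ge1$,
\[
\log_2H\;\le\;\kappa'\Bigl(\sqrt{\log R\,\log_2R}\;+\;\log B\;+\sum_{\ord_p(ab)>B}\log_2p\Bigr).
\]
\end{thm}

Our principal application concerns Szpiro's conjecture, which asserts that the minimal discriminant $\Delta_E$ and the conductor $N_E$ of an elliptic curve $E/\Q$ satisfy $\log|\Delta_E|\ll\log N_E$. Murty and Pasten \cite{MuPa} proved $\log|\Delta_E|\ll N_E\log N_E$. Pasten \cite{PaSz} has sharpened this, obtaining in particular $\log|\Delta_E|\ll N_E$ for semistable curves. Subexponential bounds are known for the integral fibres of a fixed elliptic surface \cite{CuPa}, and follow from \eqref{eqn:Pasten} for curves with full rational $2$-torsion. A single point of order $2$, as on the Frey--Hellegouarch curves used in \cite{BGPS}, has not been enough.

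\begin{thm}\label{thm:szpiro}
Let $E/\Q$ be an elliptic curve with a non-zero rational torsion point or a rational isogeny of degree $3$, and write $N=N_E$.
\begin{enumerate}[label=(\roman*)]
\item There is an effectively computable absolute constant $\kappa$ such that
\[
\log|\Delta_E|\;\le\;\exp\Bigl(\kappa\cdot\frac{\log_3N}{\log_2N}\cdot\log N\Bigr).
\]
\item If $E$ is semistable outside a finite set of primes $S$, then
\[
\log|\Delta_E|\;\le\;\exp\bigl(\kappa_S\sqrt{\log N\,\log_2N}\bigr),
\]
where $\kappa_S$ depends only on $S$.
\end{enumerate}
\end{thm}

Part (ii) uses Pasten's bounds \cite{PaSh} for products of valuations, and we make no claim about the effectivity of $\kappa_S$. The same input gives, as a by-product, an improvement of \eqref{eqn:Pasten}. It removes the side conditions from \cite[Theorem 1.4]{PaInv}.

\begin{cor}\label{cor:abc}
Coprime positive integers with $a+b=c$ satisfy
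\[
\log_2c\;\ll\;\sqrt{\log\Rad(abc)\,\log_2\Rad(abc)}.
\]
\end{cor}

When $a$ and $b$ are composed of fixed primes, Theorem~\ref{thm:precise} bounds the squarefree part of their sum from below.

\begin{cor}\label{cor:core}
Let $x>y\ge1$ be coprime integers. There is an effectively computable $\eta=\eta(x,y)>0$ such that, for all sufficiently large $k$,
\[
\Rad_2(x^k\pm y^k)\;\ge\;\exp\Bigl(\eta\cdot\frac{(\log k)^2}{\log\log k}\Bigr).
\]
\end{cor}

Stewart \cite{St} proved a bound of this shape for the full radical. Corollary~\ref{cor:core} says that it holds even after every square factor has been discarded. Finally, we return to the tau function.

\begin{thm}\label{thm:tau}
There is an effectively computable absolute constant $\eta>0$ such that, if $p$ is a prime with $\tau(p)\ne0$ and $T$ is either $\tau(p^3)$ or $\tau(p)\tau(p^2)$, then
\[
\min\{\log\Rad(T),\,P(T)\}\;\ge\;\eta\cdot\frac{\log_2p\,\log_3p}{\log_4p}.
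\]
\end{thm}

This improves \eqref{eqn:BGPS} for $k=3$. Luca and Shparlinski \cite{LuSh} had a lower bound of this order for the greatest prime factor of the triple product $\tau(p)\tau(p^2)\tau(p^3)$. We do not improve \eqref{eqn:BGPS} for $k=2$, nor do we treat all elliptic curves; see Section~\ref{sec:remarks}. We neither use nor assess the claimed proofs of the $abc$ conjecture through inter-universal Teichm\"uller theory.

\medskip

We briefly describe the proof of Theorem~\ref{thm:precise}. Put $z_0=-a/b$, and suppose that $H$ is enormous compared with $R$. We choose an integer $L$ slightly smaller than $\log H$. There are then about $L$ exponents $\omega$ for which the numbers $z_0^{\omega}$ are nearly rational, up to a common factor. Any $m$ of these exponents define a height on $\Q^{m+1}$. For a suitable choice of them, Dirichlet's theorem supplies a vector of height about $L^{-1}$. On the other hand, a determinant shows that no such vector has height much below $L^{-1/2}$. The archimedean estimate for this determinant loses $\frac12\log L$ for each of the $m$ exponents, which would be fatal. The loss is recovered exactly from the primes $\ell\le L$, half of which contribute a power of $\ell$ for each exponent.

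Several of the ingredients are borrowed.
\begin{itemize}
\item The use of an auxiliary good approximation goes back to the Thue--Siegel principle, as developed by Bombieri \cite{Bo82,Bo93}. The determinant is used in the manner of Laurent \cite{Lau} and Bost \cite{Bost}.
\item The shape of Proposition~\ref{prop:key} was suggested by Bogomolov's restriction theorem \cite[Section 7.3]{HuLe} and the arithmetic Bogomolov inequality \cite{Mo}, although we appeal to neither.
\item The gain at small primes is akin to the gain at supersingular primes in the work of the Chudnovskys \cite{ChCh}. We extract it with Dwork's exponential \cite{Dw}.
\item The archimedean estimate adapts a device from the theory of Toeplitz determinants \cite{Wi}.
\item The separation of large and small exponents by the parameter $B$ is taken from \cite{PaInv}.
\end{itemize}
We know Zhang's work only through \cite{PaABC}, and have not compared its method with ours.

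\bigskip

In Section~\ref{sec:exponents} we select the exponents. In Section~\ref{sec:det} we state the lower bound for the height and construct the determinant. Section~\ref{sec:zero} shows that the determinant is non-zero, Section~\ref{sec:local} estimates it at each place, and Section~\ref{sec:key} combines the estimates. Theorems~\ref{thm:main} and~\ref{thm:precise} are proved in Section~\ref{sec:main}, and the applications in Sections~\ref{sec:szpiro} and~\ref{sec:apps}.

\section{A supply of exponents}\label{sec:exponents}

Until the end of Section~\ref{sec:main} we fix $n\ge2$ and write $\beta=1/n$. The constants implied by $O$ and $\ll$ are effective and depend only on $n$. The letters $p$ and $\ell$ denote primes, and $\{x\}$ is the fractional part of $x$.

Let $L\ge8n$ be an integer and put $\delta=1/L$. We call a prime $\ell$ \textbf{favourable} for a real number $\omega$ if
\begin{equation}\label{eqn:fav}
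\{\ell\omega\}\;>\;\{\ell\beta\}+\ell\delta .
\end{equation}
This forces $\ell<L$. Let $\Lambda(\omega)$ be the sum of $(\log\ell)/\ell$ over the primes that are favourable for $\omega$.

\begin{lem}\label{lem:Omega}
There is a set $\Omega$ of at least $\beta L/16$ rational numbers in $[\beta/4,3\beta/4]$, any two of which differ by at least $2\delta$, such that
\[
\Lambda(\omega)\ge\tfrac12\log L-O(1)\qquad\text{for all $\omega\in\Omega$.}
\]
\end{lem}

\begin{proof}
Write $\Lambda(\omega)=\sum_{\ell\le L}\chi_\ell(\ell\omega)(\log\ell)/\ell$, where $\chi_\ell$ is the $1$-periodic indicator function of an interval of length $\max\{0,1-\{\ell\beta\}-\ell\delta\}$. The average of $\{r/n\}$ over the reduced residues $r$ modulo $n$ is $1/2$. By Mertens' theorem for progressions and Chebyshev's bound,
\[
\int_0^1\Lambda(\omega)\,d\omega\;\ge\;\sum_{\ell\le L}\frac{\log\ell}{\ell}\bigl(1-\{\ell\beta\}-\ell\delta\bigr)\;=\;\tfrac12\log L+O(1).
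\]
The Fourier coefficients satisfy $|\widehat\chi_\ell(k)|\le1/(\pi|k|)$ for $k\neq0$. For distinct primes $\ell$ and $\ell'$, the covariance of $\chi_\ell(\ell\omega)$ and $\chi_{\ell'}(\ell'\omega)$ on $[0,1]$ is $\sum_{k\ne0}\widehat\chi_\ell(k\ell')\widehat\chi_{\ell'}(-k\ell)$, which is at most $1/(3\ell\ell')$ in absolute value. Hence $\Lambda$ has bounded variance.

By Chebyshev's inequality there is a constant $C_0$, depending only on $n$, such that the set of $\omega\in[\beta/4,3\beta/4]$ with $\Lambda(\omega)\ge\frac12\log L-C_0$ has measure at least $\beta/4$. This set is a finite union of intervals. Let $\Omega$ be a maximal $2\delta$-separated set of its rational points. The closed intervals of length $4\delta$ centred at the points of $\Omega$ cover all but finitely many points of the set, so $4\delta\cdot\#\Omega\ge\beta/4$.
\end{proof}

\section{A height and a determinant}\label{sec:det}

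Let $a$, $b$, $c$ and $R$ be as in Theorem~\ref{thm:main}. By symmetry we suppose that $|a|\ge|b|$, and we put
\[
h=\log|a|,\qquad z_0=-a/b,\qquad\text{so that}\qquad 1-z_0=c/b .
\]
Let $m\ge2$ and $L\ge\max\{8n,m^3\}$ be integers, let $\omega_1,\dots,\omega_m$ be distinct elements of the set $\Omega$ of Lemma~\ref{lem:Omega}, and put $s=\delta/m$. Note that the numbers
\begin{equation}\label{eqn:sep}
\omega_i,\qquad \beta-\omega_i,\qquad |\omega_i-\omega_j|\quad(i\ne j)
\end{equation}
all lie in $[2\delta,1/2)$.

For $\bx=(X,Y_1,\dots,Y_m)$ we define the following norms, in which $i$ runs from $1$ to $m$:
\begin{align*}
\|\bx\|_p&=\max\bigl\{|a|_p^{\beta+\delta}|X|_p,\ |z_0|_p^{\omega_i}|Y_i-X|_p\bigr\}&&\text{if $p\mid a$},\\
\|\bx\|_p&=\max\bigl\{|c|_p^{-\beta}|X|_p,\ |z_0|_p^{\omega_i}|Y_i|_p\bigr\}&&\text{if $p\nmid a$},\\
\|\bx\|_\infty&=\max\bigl\{L^{1/2}|a/c|^{\beta}|X|,\ |z_0|^{\omega_i}|Y_i|\bigr\}.
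\end{align*}
For non-zero $\bx\in\Q^{m+1}$ let $\cH(\bx)=\prod_v\|\bx\|_v$, the product being over all places of $\Q$.

\begin{prop}\label{prop:key}
Every $\bx\in\Q^{m+1}$ with $X\ne0$ satisfies
\[
\log\cH(\bx)\;\ge\;-\frac12\log L-\frac{3h}{mL}-O\bigl(m(\log m+\log_2R)\bigr).
\]
\end{prop}

The proof occupies the rest of this section and the next three. By the product formula we may scale $\bx$, and so suppose that it equals $\bt=(1,\theta_1,\dots,\theta_m)$. We introduce a positive integer $d$, which will tend to infinity \emph{with everything else fixed}. The symbols $O_*$ and $o$ refer to this limit, and may depend on all the data other than $d$.

Let $\nu=(\nu_0,\dots,\nu_m)$ run over the $M=\binom{d+m}{m}$ tuples of non-negative integers with sum $d$. We write $Y^\nu=\prod_{i\ge1}Y_i^{\nu_i}$ and $\nu\cdot\omega=\sum_{i\ge1}\nu_i\omega_i$. An \textbf{index} is a pair $\iota=(\nu,k)$, where $k\ge-d$ is an integer. To it we attach
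\[
e_\iota=z^k(1-z)^{-\lfloor\nu_0\beta\rfloor}X^{\nu_0}Y^\nu,\qquad
\sigma(\iota)=k-\nu_0\beta-\nu\cdot\omega .
\]
Let $\cM$ be the $\Z$-span of the $e_\iota$. For any absolute value, and $z\ne0,1$, we have
\begin{equation}\label{eqn:eval}
|e_\iota(z;\bx)|=|z|^{\sigma(\iota)+\{\nu_0\beta\}}\Bigl|\frac{1-z}{z}\Bigr|^{\{\nu_0\beta\}}
\Bigl(\Bigl|\frac{z}{1-z}\Bigr|^{\beta}|X|\Bigr)^{\nu_0}\prod_{i\ge1}\bigl(|z|^{\omega_i}|Y_i|\bigr)^{\nu_i}.
\end{equation}

Put $D_i=X\,\partial/\partial Y_i$. If $\nu_i>0$, and $\nu^*$ is obtained from $\nu$ by adding $1$ to $\nu_0$ and subtracting $1$ from $\nu_i$, then
\begin{equation}\label{eqn:Di}
D_ie_{\nu,k}=\nu_i\,e_{\nu^*,k}\qquad\text{or}\qquad D_ie_{\nu,k}=\nu_i\,(e_{\nu^*,k}-e_{\nu^*,k+1}).
\end{equation}
The operators $D_i^j/j!$ preserve $\cM$. Hence $g=\exp(D_1+\dots+D_m)$, which is the substitution $Y_i\mapsto Y_i+X$, is an automorphism of $\cM$.

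We single out two finite sets of indices,
\[
\cC=\{\iota:\sigma(\iota)\le-\{\nu_0\beta\}\},\qquad
\cR=\{\iota:\sigma(\iota)<\delta\nu_0-sd\}.
\]
Let $\cA$ be the $\Q$-span of the $e_\iota$ with $\iota\in\cC$, and $\cB$ the $\Q$-span of those with $\iota\notin\cR$. For $\Phi=\sum_\nu\Phi_\nu(z)X^{\nu_0}Y^\nu\in\cM\otimes\Q$, we have
\begin{align}
\Phi\in\cA&\iff\deg\Phi_\nu\le\nu\cdot\omega\quad\text{for all $\nu$},\label{eqn:A}\\
\Phi\in\cB&\iff\ord_{z=0}\Phi_\nu\ge\nu_0(\beta+\delta)+\nu\cdot\omega-sd\quad\text{for all $\nu$}.\label{eqn:B}
\end{align}
Here the degree of a rational function is the order of its pole at infinity.

Given a basis $\bv_0,\dots,\bv_m$ with $\bv_0=\bt$, we expand
\[
\Phi(z;x_0\bv_0+\dots+x_m\bv_m)=\sum_{\alpha,j}\Phi_{\alpha,j}\,(z-z_0)^jx_0^{\alpha_0}\cdots x_m^{\alpha_m}.
\]
Let $\cJ$ be the set of pairs $(\alpha,j)$ with $\alpha_0+\dots+\alpha_m=d$ and $0\le j\le s\alpha_0$, and let $\jet\Phi=(\Phi_{\alpha,j})_{(\alpha,j)\in\cJ}$. Unless stated otherwise, $\bv_1,\dots,\bv_m$ are the standard unit vectors in the $Y$-directions, so that the basis has determinant $1$.

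Let $T$ be the rational matrix with columns indexed by $\cC$, whose column $\iota'$ consists of the coefficients of the $e_\iota$ ($\iota\in\cR$) in $ge_{\iota'}$, followed by $\jet e_{\iota'}$. Its kernel is
\[
\{\Phi\in\cA\;:\;g\Phi\in\cB\ \text{ and }\ \jet\Phi=0\}.
\]

\begin{lem}\label{lem:count}
The matrix $T$ has $O_*(Md)$ rows, and the numbers of its rows and columns differ by $O_*(M)$. Put
\[
Z=\frac{sMd^2}{(m+1)(m+2)}.
\]
Then, with errors $o(Z)$ and for $1\le i\le m$,
\[
\sum_{\cJ}d=(m+2)Z,\quad\sum_{\cJ}\alpha_0=2Z,\quad\sum_{\cJ}\alpha_i=Z,\quad\sum_{\cJ}j=sZ,\quad
\sum_{\cR}\nu_i-\sum_{\cC}\nu_i=-2Z .
\]
\end{lem}

\begin{proof}
For fixed $\nu$, the integers $k$ that occur in $\cR$ and in $\cC$ form two intervals beginning at $-d$. The length of the first exceeds that of the second by $s(m\nu_0-d)+O_*(1)$. For fixed $\alpha$ there are $s\alpha_0+O_*(1)$ values of $j$. The averages over $\nu$ of $\nu_0$, $\nu_0^2$ and $\nu_0\nu_i$ are
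\[
\frac{d}{m+1},\qquad\frac{2d^2}{(m+1)(m+2)}+O_*(d),\qquad\frac{d^2}{(m+1)(m+2)}+O_*(d).
\]
Thus $\sum_\nu\bigl(s(m\nu_0-d)+s\nu_0\bigr)=0$, which gives the claim about rows and columns. The five formulae follow in the same way; the last sum, for instance, is $\sum_\nu s\nu_i(m\nu_0-d)+o(Z)=mZ-(m+2)Z+o(Z)$.
\end{proof}

We show in the next section that $T$ is injective. We may therefore adjoin $O_*(M)$ standard unit columns to $T$ so as to obtain an invertible square matrix. We denote its determinant by $\cD\in\Q^\times$.

\section{A zero estimate}\label{sec:zero}

For $t\in\PP^1(\C)$ and $f\in\C(z)$, write $|f|_t=e^{-\ord_tf}$. On $W=\C(z)^{m+1}$, with coordinates $X,Y_1,\dots,Y_m$, define
\[
\|\bx\|^{(t)}=\begin{cases}
\max\{|z|_t^{\beta+\delta}|X|_t,\ |z|_t^{\omega_i}|Y_i-X|_t\}&\text{if $t=0$},\\
\max\{|1-z|_t^{-\beta}|X|_t,\ |Y_i|_t\}&\text{if $t=1$},\\
\max\{|z-z_0|_t^{s}|X|_t,\ |Y_i-\theta_iX|_t\}&\text{if $t=z_0$},\\
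\max\{|X|_t,\ |z|_t^{\omega_i}|Y_i|_t\}&\text{otherwise}.
\end{cases}
\]
In the last line, $|z|_t=1$ unless $t=\infty$. These norms make $W$ a parabolic bundle in the sense of \cite{MeSe}. They induce norms on subspaces, quotients, duals, and exterior and symmetric powers. The degree of a subspace with basis $\mathbf w_1,\dots,\mathbf w_r$ is $-\sum_t\log\|\mathbf w_1\wedge\dots\wedge\mathbf w_r\|^{(t)}$, and degrees are additive in exact sequences.

\begin{lem}\label{lem:stable}
We have $\deg W=(m+1)s$, while every proper subspace of $W$ has degree at most $0$.
\end{lem}

\begin{proof}
Let $W_0$ be the hyperplane $X=0$. It is the orthogonal sum of $m$ coordinate lines, each of degree $0$. The quotient $W/W_0$ has degree $\delta+s$. Hence $\deg W=\delta+s=(m+1)s$, and the coordinate subspaces of $W_0$ have degree $0$.

Suppose that $W''\subset W_0$ is not a coordinate subspace. From its reduced echelon form, it has two Pl\"ucker coordinates $1$ and $\varphi\ne0$ whose index sets differ only by the replacement of some $i$ by some $j$. Therefore
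\[
-\deg W''\;\ge\;\sum_t\max\{0,\rho_t\},\qquad\text{where}\quad\rho_t=\log\bigl(|\varphi|_t|z|_t^{\omega_j-\omega_i}\bigr).
\]
As $\sum_t\rho_t=0$, the right-hand side is at least $|\rho_0|$. Now $\rho_0\equiv\omega_i-\omega_j$ modulo $1$, so \eqref{eqn:sep} gives $\deg W''\le-2\delta$. This proves the lemma for subspaces of $W_0$.

Let $W'$ be a proper subspace not contained in $W_0$, and put $W''=W'\cap W_0$. If $W''$ is not a coordinate subspace, then $\deg W'\le-2\delta+(\delta+s)\le0$. Otherwise $\deg W''=0$, and some $Y_j$ vanishes on $W''$. Give the $(X,Y_j)$-plane the norms defined by the same formulae, with $i=j$ only. Projection to this plane does not increase norms, and it maps $W'$ onto a line spanned by a vector $(1,\varphi)$, with kernel $W''$. So $\deg W'$ is at most the degree of this line, which is
\[
\delta+s-\sum_t\max\{0,\rho'_t\}.
\]
Here $\rho'_t$ is the logarithm of the ratio of the second entry to the first in the definition of $\|(1,\varphi)\|^{(t)}$.

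If $\varphi$ has a pole at some $t\ne0,\infty$, then $\rho'_t\ge1/2$. If $\varphi(\infty)\ne0$, then $\rho'_\infty\ge\omega_j$. If $\varphi(0)\ne1$, then $\rho'_0\ge\beta-\omega_j$. One of these must occur, since a rational function without poles is constant. By \eqref{eqn:sep}, $\deg W'\le\delta+s-2\delta\le0$.
\end{proof}

\begin{lem}\label{lem:zero}
The matrix $T$ is injective.
\end{lem}

\begin{proof}
Let $q$ be a common denominator of $\beta$, $\delta$, $s$ and the $\omega_i$. Let $C\to\PP^1$ be the Galois cover obtained by adjoining $q$-th roots of $z$, $1-z$ and $z-z_0$. After extension of scalars to $\C(C)$, each of our norms has an orthonormal basis. The unit balls thus define a vector bundle $\mathcal W$ on $C$, and all degrees are multiplied by the degree of the cover. The maximal destabilizing subbundle of $\mathcal W$ is unique, hence Galois invariant, and so comes from a subspace of $W$. By Lemma~\ref{lem:stable}, $\mathcal W$ is semistable.

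Over $\C$, symmetric powers of a semistable bundle on a curve are semistable \cite[Corollary 6.4.14]{Laz}. We apply this to the dual of $\mathcal W$. Since $W$ has slope $s$, every line in $\Sym^dW^*$ has degree at most $-sd$.

Suppose that $\Phi\ne0$ lies in the kernel of $T$, and view it as an element of $\Sym^dW^*$. Its norm is at most $1$ at $t=1$ by the definition of $\cM$, at $t=\infty$ by \eqref{eqn:A}, and at all $t\notin\{0,1,\infty,z_0\}$. Since $g\Phi\in\cB$, the form $\Phi$ is a combination of the
\begin{equation}\label{eqn:ginv}
g^{-1}e_\iota=z^k(1-z)^{-\lfloor\nu_0\beta\rfloor}X^{\nu_0}\prod_{i\ge1}(Y_i-X)^{\nu_i}
\end{equation}
with $\iota\notin\cR$. At $t=0$ each of these has norm $e^{\delta\nu_0-\sigma(\iota)}\le e^{sd}$. Finally, $\jet\Phi=0$ says that the coefficient of $X^{\alpha_0}\prod_i(Y_i-\theta_iX)^{\alpha_i}$ in $\Phi$ vanishes at $z_0$ to order greater than $s\alpha_0$. So the norm of $\Phi$ at $z_0$ is less than $1$. The line spanned by $\Phi$ therefore has degree greater than $-sd$, which is a contradiction.
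\end{proof}

\section{Local estimates}\label{sec:local}

Let $v$ be a place of $\Q$, and let $\C_v$ be the completion of an algebraic closure of $\Q_v$. In this section we often write $|\cdot|$ for $|\cdot|_v$. By a \textbf{diagonal norm} on $\C_v^{m+1}$ we mean one of the form
\[
\|\bx\|=\max\{\varpi_0|X|,\ \varpi_1|Y_1-\gamma_1X|,\dots,\varpi_m|Y_m-\gamma_mX|\},\qquad\varpi_i>0,\quad\gamma_i\in\C_v .
\]
Its volume is $\vol=\varpi_0\varpi_1\cdots\varpi_m$. All our estimates are instances of the following lemma.

\begin{lem}\label{lem:local}
Fix a diagonal norm and positive numbers $A$ and $r\le\min\{|z_0|,|1-z_0|\}$, all independent of $d$. Suppose that for each $d$ we are given
\begin{enumerate}[label=(\alph*)]
\item matrices $U_1$ and $U_2$ of determinant $1$, the entries of $U_1$ having absolute value at most $e^{O_*(d)}$, such that the column $\iota'$ of $U_1TU_2$ consists of numbers $t_{\iota,\iota'}$ \textup{(}$\iota\in\cR$\textup{)} followed by $\jet\Psi_{\iota'}$, for some $\Psi_{\iota'}\in\cM\otimes\C_v$;
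\item positive numbers $w(\iota)$ and $K(\iota')$, with $\log w=O_*(d)$ on $\cR\cup\cC$, such that
\[
|t_{\iota,\iota'}|\le K(\iota')\frac{w(\iota)}{w(\iota')},\qquad
|\Psi_{\iota'}(z;\bx)|\le\frac{K(\iota')}{w(\iota')}A^d\|\bx\|^d\quad\text{for $|z-z_0|<r$ and all $\bx$.}
\]
\end{enumerate}
Put $A'=2A$ if $v=\infty$, and $A'=A$ otherwise. Then
\[
\log|\cD|\le\sum_{\cC}\log K+\sum_{\cR}\log w-\sum_{\cC}\log w
+Z\bigl((m+2)\log A'-s\log r+\log\|\bt\|+\log\vol\bigr)+o(Z).
\]
\end{lem}

\begin{proof}
Consider the basis dual to the linear forms $X$, $Y_i-\gamma_iX$. Discard a vector whose linear form attains the maximum in $\|\bt\|$, call the remaining vectors $\bv_1,\dots,\bv_m$, and put $\bv_0=\bt$. If $\Theta$ is the determinant of this new basis, then
\begin{equation}\label{eqn:vol}
\|\bv_0\|\cdots\|\bv_m\|=|\Theta|\cdot\vol .
\end{equation}

We recompute the jets in the new basis. As $\bv_0$ is unchanged, the new coefficient with label $(\alpha,j)$ is a combination of old coefficients with the same $j$ and with first exponent at least $\alpha_0$. These all have labels in $\cJ$. So the change is a row operation, with entries bounded by $e^{O_*(d)}$. It is block triangular, and its diagonal blocks are symmetric powers of an $m\times m$ matrix of determinant $\Theta$. It therefore multiplies $\cD$ by $\Theta^{Z_1}$, where $Z_1=\sum_{\cJ}\alpha_1$.

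If $|x_i|\le1/\|\bv_i\|$ for all $i$, then $\|\sum x_i\bv_i\|\le A'/A$. By Cauchy's inequalities, the new coefficient of $\Psi_{\iota'}$ with label $(\alpha,j)$ is bounded by $K(\iota')/w(\iota')$ times
\[
w(\alpha,j):=(A')^dr^{-j}\prod_{i\ge0}\|\bv_i\|^{\alpha_i}.
\]
Divide each row by its weight $w$, and each column $\iota'\in\cC$ by $K(\iota')/w(\iota')$. The entries in these columns are now at most $1$ in absolute value. The $O_*(M)$ adjoined columns have entries at most $e^{O_*(d)}$, and the matrix has size $O_*(Md)$. The logarithm of the rescaled determinant is thus at most $O_*(Md\log 2d)=o(Z)$. The result follows from \eqref{eqn:vol} and Lemma~\ref{lem:count}.
\end{proof}

We now write
\[
E_v=\limsup_{d\to\infty}\frac{\log|\cD|_v}{Z},\qquad
V_v=|a/c|_v^{\beta}\,|z_0|_v^{\omega_1+\dots+\omega_m}\cdot\begin{cases}|a|_v^{\delta}&\text{if $v$ is a prime dividing $a$},\\1&\text{otherwise},\end{cases}
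\]
and
\[
F_v=\log\|\bt\|_v+\log V_v-s\log|1-z_0|_v .
\]
For a prime $p$, the norm $\|\cdot\|_p$ of Section~\ref{sec:det} is diagonal, with volume $V_p$. The product formula gives
\begin{equation}\label{eqn:sumF}
\sum_vF_v=\log\cH(\bt)-\delta h .
\end{equation}

\begin{lem}\label{lem:finite}
For every prime $p$ we have $E_p\le F_p-(m+3)s\log|a|_p$.
\end{lem}

\begin{proof}
We use the norm $\|\cdot\|_p$, with $w=K=1$. The entries of $T$ in the rows $\cR$ are integers.

Suppose that $p\nmid a$, and take $r=|1-z_0|$. For $|z-z_0|<r$ we have $|z|=|z_0|\ge1$ and $|1-z|=|1-z_0|\le|z|$. By \eqref{eqn:eval}, $|e_{\iota'}(z;\bx)|\le\|\bx\|_p^d$ for $\iota'\in\cC$. So Lemma~\ref{lem:local} applies to $T$ itself, with $A=1$.

Suppose that $p\mid a$, so that $|z_0|=|a|$ and $|1-z_0|=1$. Write $ge_{\iota'}=\sum_\iota y_\iota e_\iota$ with $y_\iota\in\Z$. Then
\[
e_{\iota'}=\sum_{\iota\in\cR}y_\iota\,g^{-1}e_\iota+\Psi_{\iota'},\qquad\text{where}\quad\Psi_{\iota'}=\sum_{\iota\notin\cR}y_\iota\,g^{-1}e_\iota .
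\]
The $y_\iota$ with $\iota\in\cR$ are the entries of $T$ in the rows $\cR$. Subtracting multiples of these rows from the rows $\cJ$, with the entries of $\jet g^{-1}e_\iota$ as multipliers, we replace $\jet e_{\iota'}$ by $\jet\Psi_{\iota'}$. The multipliers are bounded by $e^{O_*(d)}$. For $|z-z_0|<|a|$ and $\iota\notin\cR$, equation \eqref{eqn:ginv} gives
\[
|g^{-1}e_\iota(z;\bx)|\le|a|^{\sigma(\iota)-\delta\nu_0}\|\bx\|_p^d\le|a|^{-sd}\|\bx\|_p^d .
\]
We apply Lemma~\ref{lem:local} with $A=|a|^{-s}$ and $r=|a|$.
\end{proof}

At small primes we can do better. For a prime $\ell$, put
\[
\lambda_\ell=\ell^{(\ell-1)/\ell^2},\qquad\exp\Bigl(x+\frac{x^\ell}{\ell}\Bigr)=\sum_{k\ge0}\xi_k\frac{x^k}{k!}.
\]
We need the following estimate, which is due to Dwork \cite{Dw}.

\begin{lem}\label{lem:dwork}
We have $|\xi_k|_\ell\le\ell(k+1)\lambda_\ell^{-k}$.
\end{lem}

\begin{proof}
The series is the product of the Artin--Hasse exponential, which has $\ell$-integral coefficients, and of the series $\exp(-x^{\ell^j}/\ell^j)$ with $j\ge2$. The coefficient of $x^k$ in the $j$-th of these has valuation at least
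\[
-\frac{k}{\ell^j}\Bigl(j+\frac1{\ell-1}\Bigr)\;\ge\;-\frac{k(2\ell-1)}{\ell^2(\ell-1)}.
\]
The same lower bound therefore holds for the valuation of $\xi_k/k!$. Legendre's formula gives $|k!|_\ell\le\ell(k+1)\ell^{-k/(\ell-1)}$, and $\frac1{\ell-1}-\frac{2\ell-1}{\ell^2(\ell-1)}=\frac{\ell-1}{\ell^2}$.
\end{proof}

\begin{lem}\label{lem:small}
Let $\ell\nmid ab$ be a prime, and let $I=I_\ell$ be the set of $i$ such that $\ell$ is favourable for $\omega_i$. Then
\[
E_\ell\le F_\ell+s\log\ell+(1-\#I)\log\lambda_\ell .
\]
\end{lem}

\begin{proof}
Write $\lambda=\lambda_\ell$ and $u=\lfloor\ell\beta\rfloor$. For $i\in I$ put $j_i=u-\lfloor\ell\omega_i\rfloor$. Let $Q_i$ be the sum of the terms of degree less than $j_i$ in $(1-z)^u$, and put $\psi_i=Q_i/(1-z)^u$. Then
\begin{equation}\label{eqn:psi}
\deg\psi_i\le j_i-1-u\le-\ell\omega_i,\qquad
\ord_{z=0}(1-\psi_i)\ge j_i>\ell(\beta+\delta-\omega_i),
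\end{equation}
where the last inequality is \eqref{eqn:fav}. Consider the commuting operators
\[
G^-=\exp\Bigl(\sum_{i\in I}\psi_i\frac{D_i^\ell}{\ell}\Bigr),\qquad
G^+=\exp\Bigl(\sum_{i\in I}(1-\psi_i)\frac{D_i^\ell}{\ell}\Bigr).
\]
They preserve $\cM$, because $(\ell t)!/(\ell^tt!)$ is an integer and $\lfloor(\nu_0+\ell)\beta\rfloor\ge\lfloor\nu_0\beta\rfloor+u$. They are unipotent, since each $D_i$ raises $\nu_0$. By \eqref{eqn:A}, \eqref{eqn:B} and \eqref{eqn:psi}, $G^-$ preserves $\cA$ and $G^+$ preserves $\cB$.

Let $U_2$ be the matrix of $G^-$ on $\cA$. Let $U_1$ act on the rows $\cR$ as $G^+$ acts on $(\cM\otimes\Q)/\cB$, and trivially on the rows $\cJ$. Then $\Psi_{\iota'}=G^-e_{\iota'}$, and $t_{\iota,\iota'}$ is the coefficient of $e_\iota$ in
\[
G^+gG^-e_{\iota'}=\prod_{i\in I}\exp\Bigl(D_i+\frac{D_i^\ell}{\ell}\Bigr)\prod_{i\notin I}\exp(D_i)\;e_{\iota'} .
\]
Write $\iota=(\nu,k)$ and $\iota'=(\nu',k')$. This coefficient vanishes unless $\nu_i\le\nu'_i$ for all $i\ge1$, and it is then an integer multiple of $\prod_{i\in I}\xi_{\nu'_i-\nu_i}$. By Lemma~\ref{lem:dwork}, the first inequality in Lemma~\ref{lem:local}(b) holds with
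\[
w(\iota)=\prod_{i\in I}\lambda^{\nu_i},\qquad K=(\ell(d+1))^m .
\]

For the second, choose $\gamma_i\in\C_\ell$ with $\gamma_i^\ell=\psi_i(z_0)$. We take $r=|c|/\ell$ and the diagonal norm
\[
\|\bx\|=\max\bigl\{|c|^{-\beta}|X|,\quad\lambda|Y_i-\gamma_iX|\ \ (i\in I),\quad|Y_i|\ \ (i\notin I)\bigr\}.
\]
On the disc $|z-z_0|<|c|$ we have $|z|=1$ and $|1-z|=|c|$, so that $|\psi_i(z)|\le|c|^{-\ell\beta}$. Hence
\[
|\gamma_i|\le|c|^{-\beta},\qquad\text{and}\qquad|\psi_i(z)-\gamma_i^\ell|\le|c|^{-\ell\beta}/\ell\quad\text{for $|z-z_0|<r$.}
\]
Now $G^-e_{\iota'}$ is obtained from $e_{\iota'}$ on replacing $Y_i^{\nu'_i}$, for each $i\in I$, by
\[
\exp\Bigl(\psi_i\frac{D_i^\ell}{\ell}\Bigr)Y_i^{\nu'_i}
=\exp\Bigl((\psi_i-\gamma_i^\ell)\frac{D_i^\ell}{\ell}\Bigr)\exp\Bigl(\gamma_iD_i+\frac{(\gamma_iD_i)^\ell}{\ell}\Bigr)(Y_i-\gamma_iX)^{\nu'_i}.
\]
The right-hand side is an integral combination of the terms
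\[
\xi_j\,(\psi_i-\gamma_i^\ell)^t\,\gamma_i^j\,X^{\ell t+j}\,(Y_i-\gamma_iX)^{\nu'_i-\ell t-j}.
\]
Since $\lambda^\ell\le\ell$, Lemma~\ref{lem:dwork} bounds each of them by $\ell(d+1)(\|\bx\|/\lambda)^{\nu'_i}$ when $|z-z_0|<r$. The other factors of $e_{\iota'}$ satisfy $|z^{k'}(1-z)^{-\lfloor\nu'_0\beta\rfloor}X^{\nu'_0}|\le\|\bx\|^{\nu'_0}$ and $|Y_i|\le\|\bx\|$ for $i\notin I$. So the second inequality in (b) holds with $A=1$.

We have $\vol=\lambda^{\#I}V_\ell$ and $\|\bt\|\le\lambda\|\bt\|_\ell$. Moreover $\sum_{\cC}\log K=o(Z)$, and Lemma~\ref{lem:count} gives
\[
\sum_{\cR}\log w-\sum_{\cC}\log w=-2\,\#I\cdot Z\log\lambda+o(Z).
\]
As $|c|=|1-z_0|$, the result follows from Lemma~\ref{lem:local}.
\end{proof}

\begin{lem}\label{lem:arch}
We have
\[
E_\infty\le F_\infty+\frac{m-1}{2}\log L+O(m\log m).
\]
\end{lem}

\begin{proof}
Put $\lambda=(m^3L)^{-1/2}$, so that $\lambda^2=s/m^2$. For every index let $w(\iota)=\lambda^{d-\nu_0}4^{\sigma(\iota)}$. For $t\in\{1,2\}$ define a norm on $\cM\otimes\C$ by
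\[
\Bigl[\sum_\iota y_\iota e_\iota\Bigr]_t=\sum_\iota|y_\iota|\frac{t^{\sigma(\iota)}}{w(\iota)} .
\]
In \eqref{eqn:Di}, the passage from $(\nu,k)$ to $(\nu^*,k)$ changes $\sigma$ by $\omega_i-\beta\in(-1,0)$. It therefore multiplies $t^\sigma/w$ by $\lambda(t/4)^{\omega_i-\beta}\le4\lambda$. Likewise the passage to $(\nu^*,k+1)$ multiplies $t^\sigma/w$ by at most $\lambda$. So $D_1+\dots+D_m$ has operator norm at most $5\lambda d$, and $g^{\pm1}$ has operator norm at most $e^{5\lambda d}$, for both values of $t$.

Let $\Pi$ be the projection that deletes the coordinates outside $\cC$. We take $U_1$ to be the identity and $\Psi_{\iota'}=\Pi g^{-1}e_{\iota'}$. The map $e_{\iota'}\mapsto\Psi_{\iota'}$ is a unipotent automorphism of $\cA$, and we let $U_2$ be its matrix. The numbers $t_{\iota,\iota'}$ are then coefficients of
\[
g\Psi_{\iota'}=e_{\iota'}-g(1-\Pi)g^{-1}e_{\iota'} .
\]
Every index outside $\cC$ has $\sigma>-1$, so $[(1-\Pi)\Phi]_1\le2[\Phi]_2$ for all $\Phi$. It follows that
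\begin{equation}\label{eqn:norms}
[g\Psi_{\iota'}]_1\le\frac{1+2e^{10\lambda d}2^{\sigma(\iota')}}{w(\iota')},\qquad
[\Psi_{\iota'}]_2\le\frac{e^{5\lambda d}2^{\sigma(\iota')}}{w(\iota')} .
\end{equation}
The first inequality in Lemma~\ref{lem:local}(b) thus holds with
\[
K(\iota')=3\max\{1,\,e^{10\lambda d}2^{\sigma(\iota')}\}.
\]

For the second we take $r=|1-z_0|/4$ and
\[
\|\bx\|=\max\{|a/c|^\beta|X|,\ \lambda|z_0|^{\omega_i}|Y_i|\}.
\]
Since $|z_0|\ge1$, we have $r\le|z_0|/2$. So for $|z-z_0|<r$,
\[
\tfrac12\le|z|\le2|z_0|,\qquad\Bigl|\frac{1-z}{z}\Bigr|\le3,\qquad\Bigl|\frac{z}{1-z}\Bigr|\le2\Bigl|\frac ac\Bigr|.
\]
For $\iota\in\cC$, equation \eqref{eqn:eval} now gives
\[
|e_\iota(z;\bx)|\le3\cdot2^{-\sigma(\iota)}\lambda^{\nu_0-d}(2\|\bx\|)^d=3\,[e_\iota]_2\,(2\|\bx\|)^d .
\]
By \eqref{eqn:norms}, the second inequality in (b) holds with $A=2$.

It remains to evaluate the terms in Lemma~\ref{lem:local}. For each $\nu$, at most $15\lambda d+1$ indices in $\cC$ have $K>3$, and each of them has $\log(K/3)\le10\lambda d$. Hence
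\[
\sum_{\cC}\log K\le150\lambda^2d^2M+o(Z)\le450Z+o(Z).
\]
For each $\nu$, the sets $\cR$ and $\cC$ differ in at most $\delta d+2$ indices, all with $|\sigma|\le\delta d+1$. Since $L\ge m^3$, we have $\delta^2d^2M\le3Z$. By Lemma~\ref{lem:count},
\[
\sum_{\cR}\log w-\sum_{\cC}\log w\le-2mZ\log\lambda+3Z\log4+o(Z).
\]
Finally, $\vol=\lambda^mV_\infty$ and $\|\bt\|\le L^{-1/2}\|\bt\|_\infty$. We obtain
\[
E_\infty\le F_\infty-m\log\lambda-\tfrac12\log L+O(m),
\]
which gives the result.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

Let $\mathcal S$ consist of $\infty$, the primes up to $L$, and the primes that divide $abc$ or the denominator of some $\theta_i$. This finite set does not depend on $d$. For $p\notin\mathcal S$ the matrix $T$ is $p$-integral, so $|\cD|_p\le1$; also $F_p=0$. Since $\cD\ne0$, the product formula gives $\sum_{v\in\mathcal S}E_v\ge0$.

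We apply Lemma~\ref{lem:arch} at $\infty$, Lemma~\ref{lem:small} at the primes $\ell\le L$ that do not divide $ab$, and Lemma~\ref{lem:finite} at the remaining primes. Note that $(m+3)s-\delta=3s$ and $s\sum_{\ell\le L}\log\ell=O(1)$. With \eqref{eqn:sumF} we obtain
\begin{equation}\label{eqn:total}
0\le\log\cH(\bt)+3sh+\frac{m-1}{2}\log L+\sum_{\ell\le L,\ \ell\nmid ab}(1-\#I_\ell)\log\lambda_\ell+O(m\log m).
\end{equation}
Now $\log\lambda_\ell=(\log\ell)/\ell-(\log\ell)/\ell^2$, so that $\sum_{\ell\le L}\log\lambda_\ell\le\log L+O(1)$. Separating the primes below and above $\log_1R$, we see that $\sum_{\ell\mid ab}(\log\ell)/\ell\ll\log_2R$. Hence, by Lemma~\ref{lem:Omega},
\[
\sum_{\ell\le L,\ \ell\nmid ab}\#I_\ell\,\log\lambda_\ell\;\ge\;\sum_{i=1}^m\bigl(\Lambda(\omega_i)-O(\log_2R)\bigr)\;\ge\;\frac m2\log L-O(m\log_2R).
\]
The terms $\frac m2\log L$ cancel in \eqref{eqn:total}, and we are left with
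\[
0\le\log\cH(\bt)+3sh+\tfrac12\log L+O\bigl(m(\log m+\log_2R)\bigr).
\]
As $s=1/(mL)$, this is Proposition~\ref{prop:key}.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:precise}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
We keep the notation $h=\log|a|=\log H$ and $z_0=-a/b$. Note that $R\ge2$. Put $\varrho=\log_1R$, and let
\[
S=\{p:\ord_p(ab)>B\},\qquad\Sigma=\sum_{p\in S}\log_2p .
\]
We may suppose that $\log h\ge C_1\sqrt{\varrho\log_2R}$, where $C_1$ is a sufficiently large constant depending on $n$. We choose
\[
m=\Bigl\lceil100\sqrt{\varrho/\log_2R}\,\Bigr\rceil,\qquad L=\Bigl\lfloor\frac{h}{\varrho+3\log h}\Bigr\rfloor .
\]
Then $\varrho\le(\log h)^2$ and $100\le m\le101\log h$. It follows that $L\ge\max\{8n,m^3\}$, and that
\begin{equation}\label{eqn:params}
\log L\ge\tfrac12\log h,\qquad h/L\le2(\varrho+3\log h),\qquad|a|^{\delta}\ge RL^3 .
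\end{equation}
Our aim is to construct a vector of small height.

For $p\mid ab$ write $e_p=\ord_p(z_0)$. We sort the elements $\omega$ of $\Omega$ into classes according to the values of the integers
\[
\bigl\lfloor\omega\lceil B\varrho\rceil\bigr\rfloor\qquad\text{and}\qquad\bigl\lfloor\{\omega e_p\}\lceil\log p\rceil\bigr\rfloor\quad(p\in S).
\]
There are at most $\lceil B\varrho\rceil\prod_{p\in S}\lceil\log p\rceil$ classes. The largest class $\Omega'$ therefore satisfies
\begin{equation}\label{eqn:class}
\log\#\Omega'\ge\log L-O(\log B+\log_2R+\Sigma).
\end{equation}
If $\#\Omega'<m$, the theorem follows from \eqref{eqn:params} and \eqref{eqn:class}, since $\log m\ll\log_2R$. So we suppose that $Q=\lfloor\#\Omega'/m\rfloor$ is positive. Note that $Q\le L$.

For $\omega\in\Omega'$ and $p\mid ab$, put $n_{p,\omega}=-\lfloor\omega e_p\rfloor$ if $p\in S$, and $n_{p,\omega}=0$ otherwise. Let $w_p$ be the least value of $n_{p,\omega}+\omega e_p$ on $\Omega'$. By the definition of the classes,
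\[
0\le n_{p,\omega}+\omega e_p-w_p\le\begin{cases}1/\log p&\text{if $p\in S$},\\1/\varrho&\text{if $p\notin S$}.\end{cases}
\]
Put $w=\prod_{p\mid ab}p^{w_p}$ and $q_\omega=\prod_{p\mid ab}p^{n_{p,\omega}}\in\Q$. Since $\#S\le\Sigma$, we have
\begin{equation}\label{eqn:q}
q_\omega|z_0|^\omega\le we^{1+\Sigma}.
\end{equation}
Next define the rational number
\[
X_0=\prod_{p\mid a}p^{\lceil w_p-(\beta+\delta)\ord_p(a)\rceil}\ \prod_{p\mid b}p^{\lceil w_p\rceil}\ \prod_{p\mid c}p^{\lceil\beta\ord_p(c)\rceil}.
\]
No rounding takes place at a prime $p\mid c$ with $n\mid\ord_p(c)$. Hence
\begin{equation}\label{eqn:X0}
X_0\,|a/c|^\beta\le wR\,|a|^{-\delta}\le wL^{-3}.
\end{equation}

For each $\omega\in\Omega'$, the partial fraction decomposition of $X_0/q_\omega$ provides $y_\omega\in\Q$ such that $(y_\omega-X_0)/q_\omega$ is $p$-integral for $p\mid a$, and $y_\omega/q_\omega$ is $p$-integral for $p\nmid a$. By Dirichlet's theorem there is an integer $f$, with $1\le f\le Q$, such that $fy_\omega/q_\omega$ lies within $1/Q$ of an integer. Since $\#\Omega'\ge mQ$, a single $f$ serves for $m$ distinct exponents $\omega_1,\dots,\omega_m\in\Omega'$. For these we choose
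\[
Y_i\in fy_{\omega_i}+q_{\omega_i}\Z\quad\text{with}\quad|Y_i|\le q_{\omega_i}/Q,
\]
and we put $\bx=(fX_0,Y_1,\dots,Y_m)$.

By construction, $\|\bx\|_p\le p^{-w_p}$ for $p\mid ab$, and $\|\bx\|_p\le1$ for all other primes. By \eqref{eqn:q} and \eqref{eqn:X0},
\[
\|\bx\|_\infty\le\max\{wQL^{-5/2},\ we^{1+\Sigma}/Q\}=we^{1+\Sigma}/Q .
\]
Thus $\cH(\bx)\le e^{1+\Sigma}/Q$, and \eqref{eqn:class} gives
\[
\log\cH(\bx)\le-\log L+O(\log B+\log_2R+\Sigma).
\]
Comparing this with Proposition~\ref{prop:key}, and using \eqref{eqn:params}, we find that
\[
\tfrac14\log h\;\le\;\tfrac12\log L\;\le\;\frac{6\varrho+18\log h}{m}+O(m\log_2R+\log B+\Sigma).
\]
Here $18/m<1/5$, while $\varrho/m$ and $m\log_2R$ are both $O(\sqrt{\varrho\log_2R})$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $B=1$ in Theorem~\ref{thm:precise}. There are $O(\log R/\log_2R)$ primes $p\le\log R$, and each has $\log_2p\le\log_3R$. A prime $p>\log R$ satisfies $\log_2p\ll\log p\cdot\log_3R/\log_2R$. Hence
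\[
\sum_{p\mid ab}\log_2p\;\ll\;\frac{\log_3R}{\log_2R}\cdot\log R,
\]
and the same bound holds for $\sqrt{\log R\,\log_2R}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:szpiro}}\label{sec:szpiro}

Let $j$ be the $j$-invariant of $E$, and $\mathrm h(j)$ its logarithmic height. We begin with a standard reduction.

\begin{lem}\label{lem:disc}
We have $\log|\Delta_E|\le\mathrm h(j)+12\log(6N)$.
\end{lem}

\begin{proof}
Let $c_4$ and $c_6$ be the invariants of a minimal model. The integral model $y^2=x^3-27c_4x-54c_6$ has discriminant $6^{12}\Delta_E$, so minimality forces
\[
\min\{3\ord_p(c_4),\,2\ord_p(c_6)\}<12+12\ord_p(6).
\]
Since $c_4^3=j\Delta_E$ and $c_6^2=(j-1728)\Delta_E$, we obtain
\[
\ord_p(\Delta_E)\le\max\{0,-\ord_p(j)\}+12+12\ord_p(6).
\]
Now multiply by $\log p$ and sum over $p\mid N$.
\end{proof}

It thus suffices to bound $\mathrm h(j)$, and we may discard finitely many values of $j$, including $0$ and $1728$. By Mazur's theorem \cite{Maz}, $E$ has a rational isogeny of degree $2$ or $3$, or a rational point of order $5$ or $7$. In each case $j=J(t)$ for a fixed rational function $J$ and a rational number $t=u/v$ in lowest terms. We use the classical parametrizations of $X_0(2)$ and $X_0(3)$, and those of $X_1(5)$ and $X_1(7)$ given in \cite{Ku}. To each we attach an exponent $n$ and a pair $(a,b)$.
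\begin{enumerate}[label=(\alph*)]
\item For an isogeny of degree $2$, we have $J=1728+(t+64)(t-8)^2/t$. Take $n=2$ and $(a,b)=(u,64v)$.
\item For an isogeny of degree $3$, we have $J=(t+27)(t+3)^3/t$. Take $n=3$ and $(a,b)=(u,27v)$.
\item For a point of order $5$, the poles of $J$ are $0$, $\infty$ and the roots of $t^2-11t-1$. Take $n=2$ and $(a,b)=(4(u^2-11uv-v^2),\,125v^2)$, so that $a+b=(2u-11v)^2$.
\item For a point of order $7$, the poles of $J$ include $0$, $1$ and $\infty$. Take $n=2$ and $(a,b)=(u,-v)$.
\end{enumerate}
In each case $\gcd(a,b)\le500$. We divide $a$ and $b$ by it, and put $c=a+b$. Outside finitely many values of $t$ we have $abc\ne0$. Moreover $\mathrm h(j)\ll1+\log H$.

Write $J$ as a quotient of coprime binary forms of equal degree with integer coefficients. Let $S_0$ consist of $2$, $3$, $5$ and the primes dividing the four resultants. For $p\notin S_0$ dividing $ab$, we then have
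\begin{equation}\label{eqn:pole}
-\ord_p(j)\ge\tfrac12\ord_p(ab)>0,
\end{equation}
so that $p\mid N$.

Now let $p\notin S_0$ be a prime of good reduction. Then $p\nmid ab$. Also $\ord_p(j)=3\ord_p(c_4)$ and $\ord_p(j-1728)=2\ord_p(c_6)$, which shows that $n\mid\ord_p(c)$ in cases (a) and (b). The same conclusion is clear in case (c). In case (d) we have $p\nmid c$, because $1$ is a pole of $J$. Hence $R\ll N$ in all cases, and part (i) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:disc}.

For part (ii) we use a theorem of Pasten \cite[Corollary 16.3]{PaSh}: if $E/\Q$ is semistable outside $S$, then
\[
\prod_{p\mid N,\ p\notin S}\ord_p(\Delta_E)\;\ll_{S,\varepsilon}\;N^{11/2+\varepsilon}.
\]
Take $B=2\exp(\sqrt{\log N\log_2N})$. If $p\notin S\cup S_0$ and $\ord_p(ab)>B$, then $\ord_p(\Delta_E)>B/2$ by \eqref{eqn:pole}. So the number of primes with $\ord_p(ab)>B$ is $O_S(\sqrt{\log N/\log_2N})$, and each of them has $\log_2p\ll\log_2N$. Part (ii) now follows from Theorem~\ref{thm:precise} and Lemma~\ref{lem:disc}.\qed

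\section{Proof of Theorem~\ref{thm:tau} and of the corollaries}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:abc}]
Put $R_0=\Rad(abc)$ and take $n=2$, so that $R\le R_0$. By \cite[Theorem 16.8]{PaSh},
\[
\prod_{p\mid abc}\ord_p(abc)\;\ll_\varepsilon\;R_0^{8/3+\varepsilon}.
\]
With $B=\exp(\sqrt{\log R_0\log_2R_0})$, there are therefore $O(\sqrt{\log R_0/\log_2R_0})$ primes with $\ord_p(ab)>B$. Now apply Theorem~\ref{thm:precise}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:core}]
Apply Theorem~\ref{thm:precise} with $n=2$, $B=1$, $a=x^k$ and $b=\pm y^k$. The sum over primes is bounded in terms of $x$ and $y$. So $\log k\ll_{x,y}\sqrt{\log R\log_2R}$, where $R=\Rad(xy)\Rad_2(x^k\pm y^k)$. This gives $\log R\gg_{x,y}(\log k)^2/\log_2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau}]
By \eqref{eqn:tau23}, $T$ is a multiple of $\tau(p)$, which is always even. Moreover $T\ne0$, because $p^{11}$ is not a square, $2p^{11}$ is a square only for $p=2$, and $\tau(2)=-24$. Chebyshev's bound gives $P(T)\gg\log\Rad(T)$, so it suffices to treat the radical.

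If $p\mid\tau(p)$, then $\Rad(T)\ge p$ and we are done. Otherwise put
\[
a=\begin{cases}\tau(p)^2/2&\text{if $T=\tau(p^3)$},\\ \tau(p)^2&\text{if $T=\tau(p)\tau(p^2)$},\end{cases}
\qquad b=p^{11}-a,\qquad c=p^{11}.
\]
These are coprime non-zero integers, and by \eqref{eqn:tau23} every prime factor of $ab$ divides $T$. With $n=11$ we have $\Rad_n(c)=1$, so that $R\le\Rad(T)$; also $H\ge p^{11}/2$. Theorem~\ref{thm:main} gives $\log_2p\ll\log R\log_3R/\log_2R$, and therefore
\[
\log R\;\gg\;\frac{\log_2p\,\log_3p}{\log_4p}.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:main} allows an arbitrary power in one of the three terms. The natural next step is to allow powers in two of them. For the equation $x^3-y^2=k$, this would give the subexponential Szpiro inequality for all elliptic curves over $\Q$. For $y^2-x^{11}=k$, it would improve \eqref{eqn:BGPS} for the odd values $\tau(p^2)$. Our argument does not reach these equations. It needs about $\log H$ exponents $\omega$ for which $z_0^\omega$ is nearly rational, and these are available because both the numerator and the denominator of $z_0$ have small radical.

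The restriction to $\Q$ also appears to matter. Over a number field of degree $f$, a heuristic count suggests that the term $\frac12\log L$ in Proposition~\ref{prop:key} is multiplied by $f$, while the saving of $\log L$ from Dirichlet's theorem is unchanged. Quadratic fields would thus lie exactly on the boundary of the method. A treatment of them should cover the values $\tau(p^4)$, the squarefree parts of general Lucas sequences, and elliptic curves with a rational isogeny of degree $5$, $7$ or $13$.

\end{document}
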